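# From normal means to linear regression: exact Bayes and minimax risks in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the normal means model determines the attainable risks in linear regression with Gaussian covariates, also when the sample size is too small for the two experiments to be close. The risks in the first model, at all noise levels, define a function of one real variable, whose minimizer gives the risk in the second. This yields the Bayes risk and the radius of the posterior distribution for an arbitrary prior of bounded signal strength, uniformly in the dimension and in the covariance of the design. The same rule characterizes all risk functions that estimators can attain. As an application we find the exact minimax risk over nearly black vectors and over strong and weak $\ell_q$-balls when the sample size is comparable to the complexity of the class. For $s$-sparse vectors in $\mathbb R^p$ with isotropic design, $p/s\to\infty$ and $s\log(p/s)/n\to\kappa$, the minimax risk tends to $e^{2\kappa}-1$. No covariance matrix gives a larger prediction risk.

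*AMS subject classifications.* 62C10, 62C20, 62J05.

*Keywords.* Gaussian sequence model, sparsity, posterior concentration, minimax risk, replica formula.

## 1. Introduction

Consider $n$ independent observations $(x_i,Y_i)$ from the linear model
$$Y_i=\langle x_i,\theta\rangle+\varepsilon_i,\qquad i=1,\dots,n, \tag{1.1}$$
where $x_i\sim N_p(0,I)$ and $\varepsilon_i\sim N(0,1)$ are independent. We impose no structure on $\theta$. Hence a model with coefficient vector $\beta$, design covariance $\Sigma$ and noise level $\sigma$ is included, by setting $\theta=\Sigma^{1/2}\beta/\sigma$. The loss $\|\hat\theta-\theta\|^2$ is then the excess prediction error in units of $\sigma^2$. We compare (1.1) with the normal means model at *precision* $t$, in which one observes
$$Z=\theta+t^{-1/2}\xi,\qquad \xi\sim N_p(0,I). \tag{1.2}$$

Much of the theory of sparse estimation was developed in model (1.2), with regression in mind. The minimax risks were found by Donoho, Johnstone, Hoch and Stern [9] and Donoho and Johnstone [8]. Castillo and van der Vaart [6] showed that posterior distributions under hierarchical priors attain the minimax rates adaptively, over nearly black vectors and over weak $\ell_q$-balls. Such results are carried over to regression one at a time, under conditions that make (1.1) resemble (1.2) with $t=n$; see Castillo, Schmidt-Hieber and van der Vaart [5].

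The resemblance is lost when $n$ is comparable to the complexity of the parameter, which is $s\log(p/s)$ for a vector with $s$ nonzero coordinates. The part of the signal that has not been recovered then acts as additional noise. We ask whether the normal means model still decides what can be achieved.

For priors with i.i.d. coordinates and $n/p\to\alpha$, an answer was predicted by the replica method (Tanaka [24], Guo and Verdú [14]). It was proved by Reeves and Pfister [21] and by Barbier et al. [1, 3]. There are extensions to particular structured priors, such as multilayer [7] and rotationally invariant [27] ones, and to certain i.i.d. priors with vanishing density of nonzero coordinates [17]. These results use the structure of the prior and concern the risk averaged over it. Dependence among the coordinates of $\theta$ is the main obstacle. It arises from hierarchical priors, and also from correlated covariates, through $\Sigma^{1/2}$.

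On the frequentist side, approximate message passing turns suitable estimators for (1.2) into estimators for (1.1), with a risk that solves a fixed point equation [4, 10]. This gives upper bounds, which need not be optimal. The minimax risk over $s$-sparse vectors is $(2+o(1))s\log(p/s)/n$ when $s/p\to0$ and $s\log p=o(n)$, by Su and Candès [23] and Guo et al. [15]. Verzelen [26] showed that beyond this range the risk grows exponentially in $s\log(p/s)/n$, with unspecified constants in the exponent. Sharp thresholds for binary signals were studied by Gamarnik and Zadik [13] and Reeves, Xu and Zadik [22].

We give a general answer. Suppose that a procedure has risk $r(v)$ at the parameter $\theta$ in model (1.2) with precision $nv$, for $0<v\le1$. Minimize
$$v\mapsto\int_0^v r(u)\,du+v-1-\log v, \tag{1.3}$$
and write the minimizer as $1/(1+D)$. Our first main result is that for *every* prior on a ball of fixed radius, $D$ is the square error of the posterior mean in regression, at most parameters drawn from the prior. Here $r$ is the risk of the posterior mean in (1.2). The approximation is uniform in the prior and in the dimension, which need bear no relation to $n$.

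A second main result involves no prior. For every procedure in (1.2) there is an estimator in (1.1) with risk at most $D$ at every $\theta$, up to a vanishing error. Conversely, every estimator in (1.1) is matched in this way by a procedure in (1.2). Thus minimax and adaptation problems for regression reduce to problems on normal means.

For sparse parameters the reduction is explicit. If $p/n\to\infty$, then the minimax risk over a class that is closed under permuting and shrinking coordinates is asymptotically
$$\sup_{\theta}\ \min_{S\subset\{1,\dots,p\}}\ \bigl(1+\|\theta_{S^c}\|^2\bigr)(p/n)^{2|S|/n}-1,$$
provided this stays bounded. We evaluate the expression for the three types of sparsity considered in [6].

The proofs use the one-observation increments of Reeves and Pfister [21] and a discrete form of the adaptive interpolation of Barbier and Macris [2]; see also Mourrat [19]. The main additional step is to evaluate (1.3) separately at each parameter, and to split an arbitrary prior into boundedly many pieces on which this function is nearly the same. This step removes the assumptions on the prior and also leads to the frequentist statements.

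Section 2 contains the results and examples. Section 3 treats priors that need no splitting, and Sections 4–6 prove the theorems.

### 1.1. Notation

We write $\mathbb B=\{\theta\in\mathbb R^p:\|\theta\|\le B\}$. The letter $c$ denotes constants that depend on $B$ only. The Frobenius norm is $\|\cdot\|_F$, the Kullback–Leibler divergence is $\mathrm{KL}$, and $\theta_S=(\theta_j:j\in S)$. Estimators may be randomized. When the parameter ranges over $\mathbb B$, they take values in $\mathbb B$, which is no loss of generality.

## 2. Main results

### 2.1. The potential

Let $G(v)=v-1-\log v$. This function is convex and nonnegative, and satisfies
$$Dv+G(v)=\log(1+D)+G\bigl(v(1+D)\bigr),\qquad D\ge0,\ v>0. \tag{2.1}$$
A *risk curve* is a bounded measurable function $r:(0,1]\to[0,\infty)$. Its *potential* and the minimum of the potential are
$$\Phi_r(v)=\int_0^v r(u)\,du+G(v),\qquad \Phi_r^*=\min_{0<v\le1}\Phi_r(v).$$
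For $\eta>0$, let $D_\eta^-(r)$ and $D_\eta^+(r)$ be the smallest and the largest $D\ge0$ such that
$$\Phi_r\bigl(1/(1+D)\bigr)\le\Phi_r^*+\eta .$$
If the potential has a unique minimizer $1/(1+D)$, then both tend to $D$ as $\eta\downarrow0$. Two numbers are needed because there may be several minimizers, as happens at a phase transition.

For continuous $r$, the stationary points solve $D=r(1/(1+D))$. This is the fixed point equation of message passing: the error $D$ is added to the noise variance. The potential selects among the solutions by comparing areas, as in the Maxwell construction of coding theory [18].

A *procedure* for model (1.2) is a family of estimators $\hat\theta_t$, one for each precision $t\in(0,n]$. Its risk curve at $\theta$ is $r_\theta(v)=E_\theta\|\hat\theta_{nv}-\theta\|^2$, which we assume measurable in $v$.

### 2.2. The posterior distribution

For a prior $\pi$ on $\mathbb B$, let $r^\pi_\theta$ be the risk curve of the posterior mean in model (1.2). In model (1.1), let $\Pi(\cdot\mid x,Y)$ be the posterior distribution and $\hat\theta^\pi$ its mean. Let $P_\theta$ be the law of the regression data, and $P_\pi=\int P_\theta\,d\pi(\theta)$.

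**Theorem 2.1 (Bayes risk).** *For all $B,\eta>0$ there exists $n_0$ such that, for $n\ge n_0$, every $p$ and every prior $\pi$ on $\mathbb B$,*
$$\int\Bigl|\frac2n\,\mathrm{KL}(P_\theta\,\|\,P_\pi)-\Phi^*_{r_\theta^\pi}\Bigr|\,d\pi(\theta)\le\eta$$
*and*
$$\int D^-_\eta(r^\pi_\theta)\,d\pi(\theta)-\eta\ \le\ \int E_\theta\|\hat\theta^\pi-\theta\|^2\,d\pi(\theta)\ \le\ \int D^+_\eta(r^\pi_\theta)\,d\pi(\theta)+\eta .$$

The potential is minimized for each $\theta$ before averaging. The order matters, for instance, for a hierarchical prior that mixes over levels of sparsity.

**Theorem 2.2 (Concentration).** *In the setting of Theorem 2.1, put $D(\theta)=D_\eta^+(r_\theta^\pi)$ and*
$$w=\eta+\int\bigl(D^+_\eta(r^\pi_\theta)-D^-_\eta(r^\pi_\theta)\bigr)\,d\pi(\theta).$$
*If the true parameter $\theta_0$ is drawn from $\pi$, then, for $n\ge n_0(B,\eta)$,*
$$E\,\bigl|\|\hat\theta^\pi-\theta_0\|^2-D(\theta_0)\bigr|+E\int\bigl|\|\theta-\theta_0\|^2-2D(\theta_0)\bigr|\,d\Pi(\theta\mid x,Y)\le c\sqrt w .$$

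Away from phase transitions $w$ is small. The posterior distribution then concentrates near the sphere of radius $\sqrt{2D(\theta_0)}$ around the true parameter.

### 2.3. Recovery at every parameter

The next theorem has no exceptional set of parameters.

**Theorem 2.3 (Equivalence).** *For all $B,\eta>0$ there exists $n_0$ such that the following hold for $n\ge n_0$ and every $p$.*

*(i) For every procedure in model (1.2), with risk curves $r_\theta$, there exists an estimator $\hat\theta$ in model (1.1) such that*
$$E_\theta\|\hat\theta-\theta\|^2\le\min\bigl\{D_\eta^+(r_\theta),\ e^{\Phi^*_{r_\theta}}-1\bigr\}+\eta\qquad\text{for all }\theta\in\mathbb B.$$

*(ii) For every estimator $\hat\theta$ in model (1.1) there exists a procedure in model (1.2), with risk curves $r_\theta$, such that*
$$E_\theta\|\hat\theta-\theta\|^2\ge D_\eta^-(r_\theta)-\eta\qquad\text{for all }\theta\in\mathbb B.$$

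Taking suprema over $\theta$ gives a formula for minimax risks.

**Corollary 2.1 (Minimax risk).** *For $n\ge n_0(B,\eta)$, the minimax risk $R_n(\Theta)$ in model (1.1) over any $\Theta\subset\mathbb B$ satisfies*
$$\inf\sup_{\theta\in\Theta}D^-_\eta(r_\theta)-\eta\le R_n(\Theta)\le\inf\sup_{\theta\in\Theta}D^+_\eta(r_\theta)+\eta,$$
*where the infima are over all procedures in model (1.2).*

Applied to a posterior mean, part (i) converts prior mass into risk.

**Corollary 2.2 (Oracle inequality).** *For $n\ge n_0(B,\eta)$ and every discrete prior $\pi$ on $\mathbb B$, there exists an estimator in model (1.1) such that*
$$1+E_\theta\|\hat\theta-\theta\|^2\le\inf_{b}\ \bigl(1+\|\theta-b\|^2\bigr)\,\pi\{b\}^{-2/n}+\eta\qquad\text{for all }\theta\in\mathbb B.$$

### 2.4. Sparse parameters

Sparsity depends on the coordinates, so in this subsection we let $x_i\sim N_p(0,\Sigma)$, for a known positive definite matrix $\Sigma$. The parameter ranges over all of $\mathbb R^p$, and $\|u\|_\Sigma^2=u^T\Sigma u$. Put $L=\log(p/n)$ and
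$$\mathcal I(\theta)=\min_{S\subset\{1,\dots,p\}}\ \min_{b:\,b_{S^c}=0}\ \bigl(1+\|\theta-b\|_\Sigma^2\bigr)\,e^{2|S|L/n}.$$
Call a set $\Theta\subset\mathbb R^p$ *solid* if it is invariant under permutations of the coordinates, and contains $\theta'$ whenever it contains a $\theta$ with $|\theta_j'|\le|\theta_j|$ for all $j$.

**Theorem 2.4 (Sparse recovery).** *Let $n\to\infty$ and $p/n\to\infty$, and fix $B\ge1$.*

*(i) For any sequence of matrices $\Sigma$ there exist estimators such that*
$$E_\theta\|\hat\theta-\theta\|_\Sigma^2\le\mathcal I(\theta)-1+o(1),$$
*uniformly over all $\theta$ with $\mathcal I(\theta)\le B$.*

*(ii) If $\Sigma=I$ and $\Theta_n$ are solid sets on which $\mathcal I\le B$, then*
$$R_n(\Theta_n)=\sup_{\theta\in\Theta_n}\mathcal I(\theta)-1+o(1).$$

The estimator in (i) does not depend on $\Theta_n$, and hence is adaptive. There is no condition on the eigenvalues of $\Sigma$, and none on the size of the large coordinates of $\theta$.

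For $\Sigma=I$ it is convenient to write
$$f_\theta(v)=\sum_{j=1}^p\min\bigl(v\theta_j^2,\,2L/n\bigr)=\min_S\bigl\{v\|\theta_{S^c}\|^2+2|S|L/n\bigr\}.$$
By (2.1),
$$\log\mathcal I(\theta)=\min_{0<v\le1}\bigl\{f_\theta(v)+G(v)\bigr\}. \tag{2.2}$$

### 2.5. Examples

**Example 2.1 (Independent coordinates).** Let $\sqrt p\,\theta_j$ be i.i.d. from a fixed law $Q$ with bounded support, and let $n/p\to\alpha\in(0,\infty)$. The posterior mean in (1.2) acts coordinatewise. By the law of large numbers, $r_\theta^\pi(v)$ tends to the Bayes risk of $Q$ in the scalar normal model with precision $\alpha v$. Theorem 2.1 then reduces to the replica formula of [1, 3, 21]. If instead the prior is placed on $\beta$, and $\Sigma$ is any matrix of bounded operator norm, the theorem applies to $\theta=\Sigma^{1/2}\beta$.

In the next three examples $\Sigma=I$. In each case $\rho$ is the familiar first order expression for the minimax risk in model (1.2) with $t=n$, and the limit in regression is $\rho+o(\rho)$ as $\rho\downarrow0$.

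**Example 2.2 (Nearly black vectors).** Let $\Theta_n$ consist of the vectors with at most $s$ nonzero coordinates. Assume that $p/s\to\infty$ and $2s\log(p/s)/n\to\rho\in(0,\infty)$. Then $p/n\to\infty$ and $L\sim\log(p/s)$. The supremum of $\mathcal I$ is $e^{2sL/n}$, attained when the $s$ coordinates are large. Hence
$$R_n(\Theta_n)\to e^{\rho}-1 .$$
By Theorem 2.4(i), this is an upper bound on the minimax prediction risk for every $\Sigma$.

For $\rho>1$ the sample size lies below the threshold $2s\log(p/s)$ at which $\ell_1$-minimization recovers sparse vectors from noiseless data [11]. The minimax risk passes through $\rho=1$ without a singularity.

**Example 2.3 (Strong balls).** Let $\Theta_n=\{\theta:\sum_j|\theta_j|^q\le C_n^q\}$, with $0<q<2$, and put $a=q/2$. Assume that $L\to\infty$, $L=o(n)$ and $C_n^q(2L/n)^{1-a}\to\rho$. Then
$$R_n(\Theta_n)\to(1+a\rho)^{1/a}-1 .$$

To see this, define $g_D(v)=\int_1^{1+D}\min(vz,1)\,dz/z$. This function equals $Dv$ on $(0,1/(1+D)]$, equals $\log(1+D)-G(v)$ on $[1/(1+D),1]$, and is constant thereafter. Suppose that $\mathcal I(\theta)=1+D$. Then $f_\theta\ge g_D$ on the middle interval by (2.2). The inequality extends to $(0,\infty)$, because $f_\theta$ is concave and nondecreasing. Since $z^a=a(1-a)\int_0^\infty\min(vz,1)v^{-a-1}\,dv$, it follows that
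$$(2L/n)^{1-a}\sum_j|\theta_j|^q=a(1-a)\int_0^\infty f_\theta(v)\,v^{-a-1}\,dv\ \ge\ \int_1^{1+D}z^{a-1}\,dz=\frac{(1+D)^a-1}{a}.$$
Conversely, take $\theta_j^2=(2L/n)e^{2Lj/n}$ for $j\le (n/2L)\log(1+D)$, and $\theta_j=0$ otherwise. By Riemann approximation, $f_\theta\to g_D$ and the last display holds with equality in the limit. Now apply Theorem 2.4(ii). The least favorable vectors have a continuum of amplitudes.

**Example 2.4 (Weak balls).** Let $\Theta_n$ consist of the vectors whose $j$th largest absolute coordinate is at most $C_nj^{-1/q}$, for every $j$. With $a$ and $L$ as before, assume that $C_n^q(2L/n)^{1-a}/(1-a)\to\rho$. The function $f_\theta$ is largest at $\theta_j=C_nj^{-1/q}$. Comparison of the sum with an integral shows that it then tends to $\rho v^a$, uniformly on $(0,1]$. Hence
$$R_n(\Theta_n)\to\exp\Bigl(\min_{0<v\le1}\bigl\{\rho v^{a}+G(v)\bigr\}\Bigr)-1 .$$

### 2.6. Discussion

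Our error terms are additive. The theorems are therefore informative when the risk is of the order of the noise variance, which complements the range treated in [5, 15, 23]. Gaussian covariates are used throughout. The estimators in Theorems 2.3 and 2.4 may depend on $\Sigma$ and $\sigma$.

These estimators come from the minimax theorem, and we make no claim about computing them. Provable samplers for spike-and-slab posteriors require substantially larger samples than those considered here; see Kumar et al. [16].

Finally, Theorem 2.2 concerns parameters that are typical for the prior. It does not describe a given posterior distribution at an atypical parameter.

## 3. Priors with concentrated information

We first record three properties of the potential. Let $r,r'$ be risk curves and $\eta\le1$.

* *Stability.* If $\sup_v|\int_0^v(r-r')|\le\delta$, then $|\Phi_r^*-\Phi_{r'}^*|\le\delta$, $D^+_\eta(r)\le D^+_{\eta+2\delta}(r')$ and $D^-_\eta(r)\ge D^-_{\eta+2\delta}(r')$.
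* *Monotonicity.* If $r\le r'$, then $D^\pm_\eta(r)\le D^\pm_\eta(r')$.
* *Boundedness.* If $r\le K$, then $\Phi_r^*\le K$ and $1+D^+_\eta(r)\le e^{K+2}$.

Stability is immediate. Boundedness follows from $G\le\Phi_r$ and $\Phi_r(1)\le K$. For monotonicity, note that $\Phi_{r'}-\Phi_r$ is nondecreasing. Hence an $\eta$-minimizer of $\Phi_r$ that lies to the left of a minimizer of $\Phi_{r'}$ is an $\eta$-minimizer of $\Phi_{r'}$, which gives the claim for $D^+_\eta$. For $D_\eta^-$, exchange the roles of the two curves, and of left and right.

Since $D^\pm_\eta$ are monotone in $\eta$, it suffices to prove Theorems 2.1 and 2.3 with $c\eta$ in place of $\eta$, for small $\eta$.

### 3.1. A joint experiment

Let $\theta\sim\pi$, for a prior on $\mathbb B$. Let $(x_i,Y_i)_{i\ge1}$ follow (1.1), and let $Z_t=t\theta+W_t$, for an independent standard Brownian motion $W$ in $\mathbb R^p$. The path of $Z$ up to time $t$ is equivalent to model (1.2) with precision $t$.

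Let $\mathcal F(m,t)$ be generated by the first $m$ regression observations and $(Z_u)_{u\le t}$. Write $\mu(m,t)$ and $C(m,t)$ for the mean and covariance of $\theta$ given $\mathcal F(m,t)$, and
$$V(m,t)=\|\theta-\mu(m,t)\|^2,\qquad M(m,t)=EV(m,t).$$
Then $V\le4B^2$ and $M\le B^2$, and $M$ is nonincreasing in both arguments.

Let $\iota(m,t)$ be the logarithm of the likelihood of these data under $\theta$, divided by their marginal likelihood. Put $j_\theta(m,t)=E_\theta\,\iota(m,t)$, and let $I(m,t)=E\,\iota(m,t)$ be the mutual information.

The posterior at $(m,t)$ is the posterior at $(m,0)$ reweighted by $b\mapsto\exp(\langle b,Z_t\rangle-t\|b\|^2/2)$. Itô's formula gives the standard identities (cf. [12, 25])
$$\iota(m,t+h)-\iota(m,t)=\frac12\int_t^{t+h}V(m,u)\,du+\int_t^{t+h}\langle\theta-\mu(m,u),dW_u\rangle \tag{3.1}$$
and $d\mu=C\,d\tilde W$, where $\tilde W$ is the innovation Brownian motion. Consequently,
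$$\partial_tI=\tfrac12M,\qquad \partial_tM=-E\|C\|_F^2,\qquad \int_0^v r^\pi_\theta(u)\,du=\frac2n\,j_\theta(0,nv). \tag{3.2}$$

The information in one further regression observation is compared with that of a Gaussian channel through
$$e(m,t)=\tfrac12\log\bigl(1+M(m,t)\bigr)-\bigl(I(m+1,t)-I(m,t)\bigr).$$
The following lemma is a conditional central limit theorem of the type used in [20, 21].

**Lemma 3.1.** *For every $A\ge1$, with all quantities evaluated at $(m,t)$,*
$$0\le e\le c\,\exp(A^2/2)\bigl(E|V-M|+E\|C\|_F\bigr)+c/A^2 .$$

*Proof.* Given the data, let $b,b'$ be independent posterior draws of $\theta-\mu$. For a new observation $(x,Y)$, the conditional density of $Y-\langle x,\mu\rangle$ given $x$ and the data is $q(y)=E_b\,\phi(y-\langle x,b\rangle)$, with $\phi$ the standard normal density. Let $g$ be the $N(0,1+M)$ density.

The increment of $I$ is the expected entropy of $q$ minus the entropy of $\phi$. Since $E\int y^2q(y)\,dy=1+M$, this gives $e=E\,\mathrm{KL}(q\|g)\ge0$.

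Put $\omega(z)=(2\pi(2+z))^{-1/2}$, which is Lipschitz on $[0,\infty)$ with constant less than $1/4$. Integrating over $y$ and $x$ gives
$$E\int(q-g)^2=E\,\omega(\|b-b'\|^2)-2E\,\omega(M+\|b\|^2)+\omega(2M).$$
The variable $\|b\|^2$ is distributed as $V$, and $E|\langle b,b'\rangle|\le E\|C\|_F$. Hence the display is at most $E|V-M|+E\|C\|_F$.

The divergence is the integral of $q\log(q/g)-q+g$. On $|y|\le A$ this function is at most $(q-g)^2/g\le c\exp(A^2/2)(q-g)^2$. On $|y|>A$ it is at most $cy^2q+g$, because $q\le1$. Since $E\int y^4q\le c$, the second region contributes at most $c/A^2$. ∎

Call $\pi$ *$\delta$-pure* if $E|\iota(m,t)-I(m,t)|\le\delta n$ for all $m\le2n$ and $t\le4n$.

**Lemma 3.2.** *Let $\pi$ be $\delta$-pure, with $\delta\le1$, and put $h=\sqrt\delta\,n$. For $m\le2n$ and $t\le3n$,*
$$E\Bigl|\frac1h\int_t^{t+h}\bigl(V(m,u)-M(m,u)\bigr)\,du\Bigr|\le4\sqrt\delta+\frac{2B}{\sqrt h}. \tag{3.3}$$
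*Furthermore, given $\epsilon>0$, for $\delta$ sufficiently small and $n\ge n_0(B,\epsilon,\delta)$,*
$$\int_0^{3n}e(m,t)\,dt\le\epsilon n,\qquad m\le2n. \tag{3.4}$$

*Proof.* The stochastic integral in (3.1) has second moment at most $B^2h$. Subtracting expectations in (3.1) gives (3.3).

We drop $m$ from the notation. As $\mu$ is a martingale, for $u\in[t,t+h]$,
$$E|V(u)-V(t)|\le4B\,E\|\mu(u)-\mu(t)\|\le4B\bigl(M(t)-M(t+h)\bigr)^{1/2}.$$
The same bound holds for $|M(u)-M(t)|$. By monotonicity, $\int_0^\infty(M(t)-M(t+h))\,dt\le B^2h$. Together with (3.3) and the Cauchy–Schwarz inequality, this yields
$$\frac1n\int_0^{3n}E|V(t)-M(t)|\,dt\le c\bigl(\delta^{1/4}+h^{-1/2}\bigr).$$
By (3.2), $\int_0^\infty E\|C\|_F^2\,dt\le B^2$, whence $n^{-1}\int_0^{3n}E\|C\|_F\,dt\le c/\sqrt n$. Integrate Lemma 3.1 over $t$, and choose first $A$, then $\delta$, then $n$. ∎

### 3.2. Interpolation

For $N\ge1$ and $t>0$, let
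$$\Psi_N(t)=I(0,t)+\frac N2\,G(t/N),\qquad F(N)=\min_{t>0}\Psi_N(t).$$

**Lemma 3.3.** *If (3.4) holds with $\epsilon\le1$, then for $N\le2n$,*
$$F(N)-c\sqrt\epsilon\,n\le I(N,0)\le F(N)+B^2\sqrt N .$$

*Proof.* We trade the regression observations for precision one at a time, along a path $t_N\le t_{N-1}\le\dots\le t_0$ with $t_N=\tau$. With $v_m=t_{m-1}-t_m$,
$$I(m,t_m)-I(m-1,t_{m-1})=\frac12\log\bigl(1+M(m-1,t_m)\bigr)-e(m-1,t_m)-\frac12\int_{t_m}^{t_m+v_m}M(m-1,u)\,du. \tag{3.5}$$

For the upper bound, take $v_m=v\in(0,1]$ constant. By (2.1) and $e\ge0$, the right side of (3.5) is at most
$$\tfrac12G(v)+\tfrac12\bigl(M(m-1,t_m)-M(m-1,t_m+v)\bigr).$$
Average over $\tau\in[0,\sqrt N]$. The difference in brackets has average at most $B^2/\sqrt N$. Sum over $m$, and use $I(N,0)\le I(N,\tau)$ and $I(0,\tau+Nv)\le I(0,Nv)+B^2\tau/2$. This gives $I(N,0)\le\Psi_N(Nv)+B^2\sqrt N$. The minimum of $\Psi_N$ is attained in $(0,N]$, so the upper bound follows.

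For the lower bound, take $v_m=1/(1+M(m-1,t_m))$. The integral in (3.5) is at most $v_mM(m-1,t_m)$. By (2.1), the right side of (3.5) is then at least $\frac12G(v_m)-e(m-1,t_m)$. Let $\bar v$ be the average of the $v_m$. By convexity of $G$,
$$I(N,\tau)\ge I(0,\tau+N\bar v)+\frac N2G(\bar v)-\sum_{m=1}^Ne(m-1,t_m)\ge F(N)-\sum_{m=1}^Ne(m-1,t_m).$$

Because $M$ is nonincreasing in $t$, the step $v_m$ is a nondecreasing function of $t_m$. Hence each map $\tau\mapsto t_m(\tau)$ satisfies $t_m(\tau')-t_m(\tau)\ge\tau'-\tau$ for $\tau'\ge\tau$. With $a=\sqrt\epsilon\,n$ we have $t_m\le3n$ for $\tau\le a$, and therefore
$$\int_0^ae\bigl(m-1,t_m(\tau)\bigr)\,d\tau\le\int_0^{3n}e(m-1,t)\,dt\le\epsilon n .$$
Average over $\tau\in[0,a]$, and use $I(N,\tau)\le I(N,0)+B^2a/2$. ∎

### 3.3. From information to risk

Bound (3.4) holds only on average over $t$. To reach $t=0$ we simulate a small amount of precision from regression observations.

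**Lemma 3.4.** *For any prior on $\mathbb B$ and $0<a\le k$, we have $M(m+k,0)\le M(m,a)+c\sqrt{a/k}$.*

*Proof.* Take $k$ new observations, and put $\lambda=1+\|\theta\|^2$ and $\hat\lambda=k^{-1}\sum_iY_i^2$. Given $\theta$ and the responses,
$$\frac1k\sum_iY_ix_i\sim N_p\Bigl(\frac{\hat\lambda}{\lambda}\,\theta,\ \frac{\hat\lambda}k\Bigl(I-\frac{\theta\theta^T}\lambda\Bigr)\Bigr).$$
The event $\hat\lambda>k/a$ has probability at most $ca/k$. On its complement, add independent $N_p(0,(1/a-\hat\lambda/k)I)$ noise.

The resulting law differs from $N_p(\theta,I/a)$ only in the direction of $\theta$. In that direction, after scaling by $\sqrt a$, the mean is shifted by at most $B\sqrt a\,|\hat\lambda/\lambda-1|$ and the variance is reduced by at most $a\hat\lambda/k$. Since $E|\hat\lambda/\lambda-1|\le\sqrt{2/k}$, the total variation distance to $N_p(\theta,I/a)$ is at most $c\sqrt{a/k}$.

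Use the simulated vector in place of $Z_a/a$ in $\mu(m,a)$. The loss is bounded by $4B^2$, so the risk changes by at most $c\sqrt{a/k}$. ∎

Let $\bar r(v)=M(0,nv)$ be the Bayes risk curve of $\pi$, and put $l=\lceil\sqrt n\rceil$.

**Proposition 3.1.** *Given $\eta>0$, let $\delta$ be sufficiently small, $n\ge n_0(B,\eta,\delta)$ and $h=\sqrt\delta\,n$. Then every $\delta$-pure prior on $\mathbb B$ satisfies*
$$\Bigl|\frac2nI(n,0)-\Phi^*_{\bar r}\Bigr|\le\eta$$
*and*
$$D^-_\eta(\bar r)-\eta\le M(n,h)\le M(n-2l,0)\le\min\bigl\{D^+_\eta(\bar r),\ e^{\Phi_{\bar r}^*}-1\bigr\}+\eta .$$

*Proof.* Fix a small $\epsilon$, and take $\delta\le\epsilon$ such that (3.4) holds. Put $a=\sqrt\epsilon\,n\ge h$ and $k=\lceil\epsilon^{1/4}n\rceil$. For large $n$ we have $k\ge2l$, and $|I(N,0)-F(N)|\le ca$ for $N\le2n$ by Lemma 3.3. Since $\Phi_{\bar r}(v)=2\Psi_n(nv)/n$, the first assertion follows.

Let $T_N$ minimize $\Psi_N$. Setting the derivative to zero gives $M(0,T_N)=N/T_N-1$. Hence $N/(1+B^2)\le T_N\le N$. Moreover $I(0,T_N)\ge T_NM(0,T_N)/2=(N-T_N)/2$, so that
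$$F(N)\ge\frac N2\log(N/T_N). \tag{3.6}$$

Viewing $N$ as a real variable, we have $\partial_N\Psi_N(t)=\frac12\log(N/t)$. This is bounded by $c$ when $N$ and $t$ range over $[n/(2+2B^2),2n]$. Thus for $|N-n|\le3k$ we have $|F(N)-F(n)|\le ck$ and
$$\Psi_n(T_N\wedge n)\le\Psi_n(T_N)\le F(n)+ck .$$
For $\epsilon$ small enough, it follows that
$$D^-_\eta(\bar r)\le\frac n{T_N\wedge n}-1\le D^+_\eta(\bar r),\qquad |N-n|\le3k. \tag{3.7}$$
The formula for $\partial_N\Psi_N$ also gives
$$F(n+2k)-F(n+k)\ge\frac k2\log\frac n{T_{n+2k}},\qquad F(n-2k)-F(n-3k)\le\frac k2\log\frac n{T_{n-3k}}. \tag{3.8}$$

*Lower bound.* Since $e\ge0$ and $M$ is monotone,
$$\frac k2\log\bigl(1+M(n+k,0)\bigr)\ge I(n+2k,0)-I(n+k,0)\ge\frac k2\log\frac n{T_{n+2k}}-ca .$$
As also $M\ge0$, (3.7) gives $M(n+k,0)\ge D_\eta^-(\bar r)-ca/k$. By Lemma 3.4,
$$M(n,h)\ge M(n,a)\ge D^-_\eta(\bar r)-c\sqrt{a/k}.$$

*Upper bound.* Sum the definition of $e(m,\tau)$ over $n-3k\le m<n-2k$, and average over $\tau\in[0,a]$. By monotonicity of $M$, (3.4) and (3.8),
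$$\frac k2\log\bigl(1+M(n-2k,a)\bigr)\le I(n-2k,0)-I(n-3k,0)+\frac{B^2a}2+k\sqrt\epsilon\le\frac k2\log\frac n{T_{n-3k}}+ca .$$
By Lemma 3.4,
$$M(n-2l,0)\le M(n-k,0)\le\frac n{T_{n-3k}}-1+c\sqrt{a/k}.$$
Now use (3.7) for the first term of the minimum. For the second, (3.6) gives $\log(n/T_{n-3k})\le\Phi^*_{\bar r}+ck/n$. All error terms are at most $c\epsilon^{1/8}$. ∎

## 4. Proof of Theorems 2.1 and 2.2

For a set $A$ of positive prior mass, a subscript $A$ refers to the conditional prior $\pi_A=\pi(\cdot\mid A)$. Quantities without a subscript refer to $\pi$.

**Lemma 4.1.** *For every $\delta>0$ there exist $K$ and $n_0$, depending on $B$ and $\delta$ only, with the following property. For $n\ge n_0$ and every prior $\pi$, the ball $\mathbb B$ has a measurable partition into at most $K$ sets such that, if $A$ is a measurable subset of one of them and $\pi(A)\ge n^{-1/2}$, then $\pi_A$ is $\delta$-pure and*
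$$|I_A(m,t)-j_\theta(m,t)|\le\delta n,\qquad\theta\in A,\ m\le2n,\ t\le4n .$$

*Proof.* We have $j_\theta(0,0)=0$, and $0\le\partial_tj_\theta\le2B^2$ by (3.1). The increment $j_\theta(m+1,t)-j_\theta(m,t)$ is the expected divergence from $N(\langle x,\theta\rangle,1)$ to a mixture of the laws $N(\langle x,b\rangle,1)$, with $b\in\mathbb B$. By convexity it lies in $[0,2B^2]$.

Thus the functions $j_\theta/n$, in the variables $(m/n,t/n)$, are uniformly Lipschitz. We round their values on a finite grid. This gives a partition into $K(B,\delta)$ sets, on each of which $j_\theta(m,t)$ varies by at most $\delta n/4$, for all $m\le2n$ and $t\le4n$.

Next we bound the fluctuations of $\iota$ given $\theta$. Let $X$ be the $m\times p$ design matrix, and write $W_t=\sqrt t\,\xi$. Then $\iota=-\log\int e^{H(b)}\,d\pi(b)$, where
$$H(b)=-\tfrac12\|\varepsilon+X(\theta-b)\|^2+\tfrac12\|\varepsilon\|^2+\sqrt t\,\langle b-\theta,\xi\rangle-\tfrac t2\|b-\theta\|^2 .$$
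By Jensen's inequality, the square norm of the gradient of $\iota$ with respect to $(\varepsilon,X,\xi)$ is at most the posterior expectation of
$$\|X(b-\theta)\|^2+4B^2\|Y-Xb\|^2+4B^2t .$$
When $\theta\sim\pi$, a posterior draw $b$ has the same joint law with the data as $\theta$. Hence $E\|Y-Xb\|^2=m$, and so $E\|X(b-\theta)\|^2\le4m$. The Gaussian Poincaré inequality gives $E(\iota-j_\theta)^2\le cn$. Therefore
$$E_A|\iota-j_\theta|\le\bigl(cn/\pi(A)\bigr)^{1/2}\le cn^{3/4}.$$

Finally, Bayes's rule gives $\iota_A-\iota=\log\pi(A)-\log P(\theta\in A\mid\mathcal F(m,t))$. The $E_A$-expectation of $-\log P(\theta\in A\mid\mathcal F(m,t))$ equals $-\log\pi(A)$ minus a Kullback–Leibler divergence. Hence $E_A|\iota_A-\iota|\le2\log(1/\pi(A))\le\log n$.

For large $n$ we conclude that $E_A|\iota_A-j_{\theta'}|\le\delta n/2$, for every fixed $\theta'\in A$. Both assertions follow. ∎

### 4.1. Proof of Theorem 2.1

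Given $\eta$, choose $\delta\le\eta^2$ as in Proposition 3.1. Take the partition of Lemma 4.1, or any refinement of it whose number of cells is bounded in terms of $B$ and $\eta$. Call a cell *heavy* if its prior mass is at least $n^{-1/2}$. For large $n$, the other cells have total mass at most $\eta$.

Let $\theta$ belong to a heavy cell $A$. By (3.2) and Lemma 4.1, the integrals of $r_\theta^\pi$ and $\bar r_A$ differ by at most $2\delta$. Proposition 3.1 and stability then give $|2j_\theta(n,0)/n-\Phi^*_{r^\pi_\theta}|\le c\eta$. Since $j_\theta(n,0)=\mathrm{KL}(P_\theta\|P_\pi)$, this proves the first assertion. They also give
$$D^-_{5\eta}(r^\pi_\theta)-\eta\le M_A(n,h)\le M_A(n-2l,0)\le D^+_{5\eta}(r^\pi_\theta)+\eta,\qquad\theta\in A. \tag{4.1}$$

We claim that, for large $n$,
$$\sum_A\pi(A)\,M_A(n,h)\le M(n,0)\le M(n-l,0)\le\sum_A\pi(A)\,M_A(n-2l,0)+\eta. \tag{4.2}$$
The first two inequalities hold because additional information reduces the Bayes risk. For the third, compute the estimators $\mu_A(n-2l,0)$ for all cells of positive mass, and select the one with the smallest mean square residual on $l$ further observations. Given the first sample, each of these criteria has mean $1+\|\mu_A-\theta\|^2$ and variance at most $c/l$. Hence the expected loss of the selected estimator exceeds that of the best one by at most $c/\sqrt l$ times the number of cells.

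The bounds on the Bayes risk $M(n,0)$ follow from (4.1) and (4.2). ∎

### 4.2. Proof of Theorem 2.2

We use the preceding argument with $\eta/5$ in place of $\eta$. By (4.1) and (4.2), the extreme terms of (4.2) differ by at most $cw$.

Let $A$ now denote the cell that contains $\theta_0$. Consider any $\sigma$-field that contains $\mathcal F(n-l,0)$ and is contained in the one generated by $\mathcal F(n,h)$ and $A$. By Pythagoras' theorem, the corresponding conditional mean of $\theta_0$ is within mean square distance $cw$ of $\mu_A(n,h)$. In particular, with $\hat\theta=\hat\theta^\pi=\mu(n,0)$,
$$E\|\mu(n-l,0)-\hat\theta\|^2\le cw,\qquad E\|\mu_A(n,u)-\hat\theta\|^2\le cw,\quad0\le u\le h. \tag{4.3}$$

Put $V=\|\hat\theta-\theta_0\|^2$. By (4.3), $V$ is within $c\sqrt w$ in $L_1$ of the average of $V_A(n,u)$ over $u\in[0,h]$. On a heavy cell, (3.3) shows that this average is within $c\eta$ in $L_1$ of the average of $M_A(n,u)$. The latter lies between the bounds in (4.1). Hence $E|V-D(\theta_0)|\le c\sqrt w$.

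Now let $\theta$ be a posterior draw, and write
$$\|\theta-\theta_0\|^2=V+\|\theta-\hat\theta\|^2-2\langle\theta-\hat\theta,\theta_0-\hat\theta\rangle .$$
Let $\hat V+1$ be the mean square residual of $\mu(n-l,0)$ on the last $l$ observations. By (4.3), $E|\hat V-V|\le c\sqrt w+c/\sqrt l$. Since $\hat V$ is a function of the data, the same bound holds with $\|\theta-\hat\theta\|^2$ in place of $V$. Thus the second term is within $c\sqrt w$ of $V$ in $L_1$.

The inner product has absolute mean at most $E\|C(n,0)\|_F$. By the law of total covariance and (4.3),
$$E\|C(n,0)\|_F\le E\|C_A(n,u)\|_F+cw,\qquad 0\le u\le h.$$
By (3.2), the first term on the right has average at most $B/\sqrt h$ over $u\in[0,h]$. Since $w\le c$, the theorem follows. ∎

## 5. Proof of Theorem 2.3

Partition $\mathbb B$ into finitely many sets of diameter at most $\eta/\sqrt n$, which we call *patches*. By Pinsker's inequality, two parameters in one patch give laws at total variation distance at most $\eta$. This holds in model (1.1), and in model (1.2) for all $t\le n$. Hence the risk of any estimator varies by at most $c\eta$ over a patch.

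The integrals $v\mapsto\int_0^vr$ of curves $r\le4B^2$ are uniformly Lipschitz. Such curves can therefore be divided into $K_1(B,\eta)$ *classes*, within each of which the integrals differ by at most $\eta$.

### 5.1. Proof of (i)

Let $\pi$ be a finitely supported prior. Refine the partition of Lemma 4.1 according to the class of $r_\theta$, and let $A$ be a heavy cell. The posterior mean has minimal Bayes risk at each precision, so
$$\bar r_A\le\int r_{\theta'}\,d\pi_A(\theta').$$
The integral of the curve on the right is within $\eta$ of that of $r_\theta$, for every $\theta\in A$. By Proposition 3.1, monotonicity and stability,
$$M_A(n-2l,0)\le U(\theta)+c\eta,\qquad U(\theta)\triangleq\min\bigl\{D^+_{3\eta}(r_\theta),\ e^{\Phi^*_{r_\theta}}-1\bigr\},\qquad\theta\in A.$$
By (4.2), the Bayes risk of $\pi$ in regression is at most $\int U\,d\pi+c\eta$.

Choose in each patch a point $\theta_j$ at which $U$ is within $\eta$ of its infimum over the patch. The risk vectors of all estimators at these points form a bounded convex set. By the minimax theorem for finite parameter sets,
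$$\inf_{\hat\theta}\max_j\bigl(E_{\theta_j}\|\hat\theta-\theta_j\|^2-U(\theta_j)\bigr)=\max_\pi\inf_{\hat\theta}\int\bigl(E_\theta\|\hat\theta-\theta\|^2-U(\theta)\bigr)\,d\pi(\theta)\le c\eta .$$
An estimator that attains the left side to within $\eta$ has risk at most $U(\theta)+c\eta$ at every $\theta\in\mathbb B$. ∎

### 5.2. Proof of (ii)

Let $R(\theta)$ be the risk of the given estimator, and let $\Theta_0$ contain one point of each patch. Call a prior $\pi$ on $\Theta_0$ *good for $\theta$* if
$$D^-_{5\eta}(r_\theta^\pi)\le R(\theta)+2\eta .$$

Given $\pi$, refine the partition of Lemma 4.1 so that $R$ varies by at most $\eta$ on each cell. For $\theta$ in a heavy cell $A$, (4.1) gives
$$R(\theta)+\eta\ge\int R\,d\pi_A\ge M_A(n,h)\ge D^-_{5\eta}(r^\pi_\theta)-\eta .$$
So every prior is good for a set of parameters to which it gives mass at least $1/2$.

Only finitely many subsets of $\Theta_0$ can occur as such sets. By the minimax theorem for matrix games, there is a distribution $\Lambda$ on finitely many priors such that, for every $\theta\in\Theta_0$, a prior drawn from $\Lambda$ is good for $\theta$ with probability at least $1/2$.

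Choose $J$ such that $(1-1/(2K_1))^J\le\eta$, and define a procedure as follows. For $t\le\sqrt n$, return $0$. For $t>\sqrt n$, add and subtract independent noise to split the observation into two independent ones, with precisions $t-\sqrt n$ and $\sqrt n$. Draw $J$ priors independently from $\Lambda$, and compute their posterior means from the first observation. Return the one closest to the second observation. The expected loss of this choice exceeds that of the best of the $J$ candidates by at most $cJn^{-1/4}$.

Fix $\theta\in\Theta_0$. There is a class of curves such that, with $\Lambda$-probability at least $1/(2K_1)$, the prior $\pi$ is good for $\theta$ and $r^\pi_\theta$ belongs to this class. Let $\tilde r$ be the conditional mean of $r_\theta^\pi$ given this event. With probability at least $1-\eta$, one of the $J$ priors falls in the event. Comparing with the first such prior, we find, for large $n$,
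$$r_{\theta'}(v)\le\tilde r(v-n^{-1/2})+c\eta,\qquad v>n^{-1/2},$$
for all $\theta'$ in the patch of $\theta$. For smaller $v$ we have $r_{\theta'}(v)\le4B^2$.

The integral of this dominating curve is within $c\eta$ of the integral of $r_\theta^\pi$, for some $\pi$ that is good for $\theta$. Monotonicity and stability give $D^-_{c\eta}(r_{\theta'})\le R(\theta')+c\eta$. ∎

### 5.3. Proof of the corollaries

Corollary 2.1 is immediate from the theorem. For Corollary 2.2, apply part (i) to the posterior mean under $\pi$. The marginal likelihood is at least $\pi\{b\}$ times the likelihood at $b$, as in the redundancy bounds of Yang and Barron [28]. By (3.2), therefore,
$$\int_0^vr^\pi_\theta(u)\,du\le v\|\theta-b\|^2+\frac2n\log\frac1{\pi\{b\}} .$$
By (2.1), $\Phi^*_{r_\theta^\pi}\le\log(1+\|\theta-b\|^2)-(2/n)\log\pi\{b\}$. ∎

## 6. Proof of Theorem 2.4

### 6.1. Upper bound

In this subsection, norms and balls in $\mathbb R^p$ refer to $\|\cdot\|_\Sigma$. Suppose that $\mathcal I(\theta)\le B$, and let $(S,b)$ attain the minimum that defines $\mathcal I(\theta)$. Then $\|\theta-b\|^2\le B$ and $|S|\le s\triangleq\lfloor n\log B/(2L)\rfloor=o(n)$. Uniformly in $k\le2s$,
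$$\log\binom pk\le kL+k\log(en/k)=kL+o(n). \tag{6.1}$$

*Localization.* Fix $\gamma\in(0,1/2)$. Let $\tilde\theta$ be a least squares estimator over the $s$-sparse vectors, based on the first $m=\lceil\gamma n\rceil$ observations $(X,Y)$. If $s=0$, then $\tilde\theta=b=0$. Otherwise, let $\lambda$ be the minimum of $\|Xu\|_2/(\sqrt m\,\|u\|)$ over the nonzero $2s$-sparse vectors $u$.

We use the following bound of Chen and Dongarra, in the form given by Halko, Martinsson and Tropp [29]. For an $m\times d$ standard Gaussian matrix with $2\le d\le m/2$, the smallest singular value is at most $z\sqrt m$ with probability at most $(2ez)^{m/2}$, for $z\le1/(2e)$. By (6.1) and a union bound over supports,
$$P(\lambda\le z)\le e^{cn}(2ez)^{m/2}.$$
Hence $E\lambda^{-8}$ is bounded in terms of $B$ and $\gamma$, for large $n$.

The least squares property gives $\|\tilde\theta-b\|\le2\|Y-Xb\|_2/(\lambda\sqrt m)$, and $\|Y-Xb\|_2^2$ is distributed as $(1+\|\theta-b\|^2)\chi^2_m$. By the Cauchy–Schwarz inequality, $E\|\tilde\theta-\theta\|^4\le K(B,\gamma)$. We round $\tilde\theta$ to a point with rational coordinates within distance 1, which preserves a bound of this form. Then only countably many values of $\tilde\theta$ occur.

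*Estimation.* Fix a large radius $B'$, and condition on $\tilde\theta$. For each $S'$ with $|S'|\le s$, take a $\gamma$-net of the vectors supported on $S'$ that lie within distance $B'$ of $\tilde\theta$. This net can be chosen to have at most $(1+2B'/\gamma)^s=e^{o(n)}$ points.

Define a prior by the hierarchical scheme of [6]. Choose a dimension uniformly from $\{0,\dots,s\}$, then a support $S'$ of that size uniformly, and then a point of its net uniformly. If the net is empty, choose $\tilde\theta$. By (6.1), each point of the net of $S'$ has mass at least $\exp(-|S'|L-o(n))$.

Apply Corollary 2.2, with radius $B'$ and $\eta=\gamma$, to the remaining $n-m$ observations, with responses $Y_i-\langle x_i,\tilde\theta\rangle$ and parameter $\Sigma^{1/2}(\theta-\tilde\theta)$. On the event $\|\tilde\theta-\theta\|\le B'-\sqrt B$, both $\theta$ and $b$ are within distance $B'$ of $\tilde\theta$. The conditional risk of the resulting estimator is then at most
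$$\bigl(1+(\|\theta-b\|+\gamma)^2\bigr)\exp\Bigl(\frac{2|S|L+o(n)}{n-m}\Bigr)-1+\gamma\ \le\ \mathcal I(\theta)-1+c\gamma+o(1).$$
On the complementary event the loss is at most $(B'+\|\tilde\theta-\theta\|)^2$. By the fourth moment bound, its contribution to the risk is at most $\gamma$ if $B'$ is large enough. Letting $\gamma$ tend to zero slowly proves (i), and hence also the upper bound in (ii).

### 6.2. Lower bound

Let $\Sigma=I$, and fix $\delta>0$. Let $\theta\in\Theta_n$ satisfy $\mathcal I(\theta)\ge e^\delta$, and put $D=e^{-\delta}\mathcal I(\theta)-1$. It suffices to show that $R_n(\Theta_n)\ge D-o(1)$, uniformly in $\theta$.

*Truncation.* Since $D\le\|\theta\|^2$, there is a level $z$ such that the vector $b$ with coordinates $b_j=|\theta_j|\wedge z$ has $\|b\|^2=D$. By separating the cases $vz^2\le2L/n$ and $vz^2>2L/n$, we see that $f_b(v)=\min\{f_\theta(v),Dv\}$. By (2.2),
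$$f_b(v)+G(v)\ge\min\bigl\{\log(1+D)+\delta,\ Dv+G(v)\bigr\}. \tag{6.2}$$

*The prior.* We use independent blocks, as is customary for sparse lower bounds. Order the coordinates so that $b_1\ge b_2\ge\cdots$, and put $k=\lceil n\sqrt L\rceil$ and $N=\lfloor p/(kL)\rfloor$. Then $\log N\sim L$.

Reserve $k$ disjoint blocks of $N$ coordinates. For $j\le k$, place $b_j$ at a uniformly chosen position of the $j$th block, with zeros elsewhere in the block. Fill the remaining coordinates with $b_{k+1},b_{k+2},\dots$, multiplied by random signs. All choices are independent. At most $p/L$ of the smallest $b_j$ are left out, and their squares sum to at most $D/L$.

Since $\Theta_n$ is solid, this prior $\pi$ is supported on $\Theta_n$. By symmetry, $r^\pi_{\theta'}$ equals the Bayes risk curve $\bar r$ at every point $\theta'$ of its support.

*The Bayes risk curve.* Let $t\le n$ and fix $\gamma\in(0,1)$. For $j>k$ we have $tb_j^2\le nD/k\to0$. The Bayes risk for a coordinate $\pm b_j$ is therefore $(1-o(1))b_j^2$, uniformly.

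For $j\le k$, the Bayes risk of the block is $b_j^2(1-E\varpi)$, where $\varpi$ is the posterior probability of the true position. We have $\varpi\le1/(1+N')$, where $N'$ counts the other positions in the block with a larger observation. Given the noise $\xi$ at the true position, $N'$ is binomial with $N-1$ trials and success probability $P(N(0,1)>\sqrt t\,b_j+\xi)$. If $tb_j^2\le2(1-\gamma)L$, then $N'\to\infty$ in probability, uniformly in $j$ and $t$. The Bayes risk of the block is then again $(1-o(1))b_j^2$.

Consequently, uniformly in $v$,
$$D\ge\bar r(v)\ge\sum_jb_j^2\,1\{vb_j^2\le2(1-\gamma)L/n\}-o(1).$$
Integrating gives
$$Dv\ge\int_0^v\bar r\ge f_b(v)-\gamma D-o(1).$$

*Conclusion.* The left inequality shows that $\Phi^*_{\bar r}\le\log(1+D)$. Take $\gamma$ and $\eta$ such that $\eta+\gamma B<\delta/2$. By (6.2) and (2.1), for large $n$ every $\eta$-minimizer $v$ of $\Phi_{\bar r}$ satisfies
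$$G\bigl(v(1+D)\bigr)\le\eta+\gamma B+o(1).$$
Hence $D^-_\eta(\bar r)$ is arbitrarily close to $D$ when $\eta$ and $\gamma$ are small. By Theorem 2.1, the Bayes risk of $\pi$ in regression is at least $D^-_\eta(\bar r)-\eta$. This is a lower bound for $R_n(\Theta_n)$, which completes the proof. ∎
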